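# Submodular minimization in $O(\min\{M,\sqrt n\}\log(nM))$ parallel rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a submodular function on $n$ elements with integer values in $[-M,M]$. We minimize $f$ in $O(\min\{M,\sqrt n\}\log(nM))$ rounds of evaluation queries, using $\mathrm{poly}(n,\log M)$ queries in total. The best previous bound was $\widetilde O(\min\{n^{1/3}M^{2/3},n\})$ rounds. We also show that $O(M^2)$ rounds and $\mathrm{poly}(n)$ queries suffice. These results answer two questions of Chakrabarty, Graur, Jiang and Sidford. For additive error $\varepsilon$ on functions bounded by 1, we use $O(\varepsilon^{-1}\log(n/\varepsilon))$ rounds, which matches the known lower bound in terms of $\varepsilon$ up to logarithmic factors. Finally, we solve matroid intersection in $O(\sqrt n\log n)$ rounds of rank queries.

## 1. Introduction

Let $V=[n]$ with $n\ge2$. Let $f:2^V\to\mathbb R$ be submodular, and put $f^*=\min f$. An algorithm accesses $f$ in *rounds*. In each round it submits a batch of evaluation queries, which may depend on the answers from earlier rounds.

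As in [CGJS23], we count rounds and queries, not the depth of the computation between rounds. Algorithms may use real arithmetic and sample Gaussians. Our randomized algorithms succeed with probability at least $2/3$. Running $O(\log(1/p))$ copies in parallel and keeping the best output reduces the failure probability to $p$.

### Previous results

Suppose $f$ is integer valued and $|f|\le M$. To my knowledge, the best previous bounds are the following.

* Chakrabarty, Graur, Jiang and Sidford [CGJS23] use $\widetilde O(n^{1/3}M^{2/3})$ rounds and $\widetilde O(n^2M^2)$ queries. For real-valued $f$ with $|f|\le1$, they reach additive error $\varepsilon$ in $\widetilde O(n^{1/3}\varepsilon^{-2/3})$ rounds. They also give a two-round algorithm with $O(n^{M+1})$ queries.
* Jiang [Jia] uses $O(n\log n)$ rounds and $O(n^2\log n)$ queries for any $M$. Ene and Nguyen [EN] recently obtained this query bound in polynomial time.
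* If $f$ is promised to have a minimizer of size at most $k$, then $\widetilde O(\mathrm{poly}(k)\log M)$ rounds suffice [GJS].
* With polynomially many queries, $\widetilde\Omega(n^{1/3})$ rounds are necessary when $M=n$, and $\widetilde\Omega(1/\varepsilon)$ rounds can be necessary for additive error $\varepsilon$ [CCK]. When $M=n^{\Theta(n)}$, $\widetilde\Omega(n)$ rounds are necessary [CGJS22].

The paper [CGJS23] closes with two questions about submodular minimization. Is there an $o(n)$-round algorithm with polylogarithmic dependence on $M$? Is there a $\mathrm{poly}(M)$-round algorithm with $\mathrm{poly}(n)$ queries? We answer both affirmatively.

### New results

**Theorem 1.** An integer-valued submodular function with $|f|\le M$ can be minimized in
$$O\big(\min\{M,\sqrt n\}\cdot\log(nM)\big)$$
rounds with $\mathrm{poly}(n,\log M)$ queries.

This follows by applying the next theorem to $f/M$ with $\varepsilon=1/(2M)$.

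**Theorem 2.** Let $f$ be submodular with $|f|\le1$, and let $0<\varepsilon\le1/2$. A set $S$ with $f(S)\le f^*+\varepsilon$ can be found in
$$O\big(\min\{1/\varepsilon,\sqrt n\}\cdot\log(n/\varepsilon)\big)$$
rounds with $\mathrm{poly}(n,\log(1/\varepsilon))$ queries.

**Theorem 3.** An integer-valued submodular function with $|f|\le M$ can be minimized in $O(M^2)$ rounds with $\mathrm{poly}(n)$ queries. The round bound does not depend on $n$, and the query bound does not depend on $M$.

**Theorem 4.** A largest common independent set of two matroids on $n$ elements can be found in $O(\sqrt n\log n)$ rounds with $\mathrm{poly}(n)$ rank queries.

The table compares round complexities, up to logarithmic factors.

| Problem | Previous | This paper |
|---|---|---|
| Exact, range $M$ | $\min\{n^{1/3}M^{2/3},\,n\}$ | $\min\{M,\sqrt n\}$ |
| Exact, $M=n$ | $n$ | $\sqrt n$ |
| Additive error $\varepsilon$ | $\min\{n^{1/3}\varepsilon^{-2/3},\,n\}$ | $\min\{1/\varepsilon,\sqrt n\}$ |
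| Matroid intersection, rank oracle | $n^{2/3}$ [BT] | $\sqrt n$ |

Since $\min\{M,\sqrt n\}\le n^{1/6}M^{2/3}$, Theorem 1 improves the main bound of [CGJS23] by a factor of at least $n^{1/6}$ for every $M$, up to logarithms.

The gain is in rounds. Our $\widetilde O(1/\varepsilon)$-round algorithm makes $\widetilde O(n^2/\varepsilon^3)$ queries, and the query bound of our $\widetilde O(\sqrt n)$-round algorithm is a polynomial of large degree. For polynomially bounded $M$, the gap between $n^{1/3}$ and $n^{1/2}$ remains open.

### Ideas and their sources

Both main algorithms use one structural fact. The Lovász extension can have $n!$ linear pieces, but it bends only in the $\binom n2$ directions $e_i-e_j$.

The first algorithm (Sections 3 and 4) follows a central path in the space of Gaussian distributions. The objective is that of Gaussian variational inference, whose convexity is known [CB]. The schedule is that of interior-point methods [Ren] and simulated annealing [KV]. One batch of queries lets us optimize over all nearby Gaussians by importance sampling. This extends the reweighting idea of [CJJ+] from means to covariances. The main new step is Lemma 9, which shows that the path is short when the function bends in few directions.

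The second algorithm (Section 5) uses randomized smoothing [DBW] with a separate, changing noise level for each coordinate. It is inspired by Sherman's area convexity [She] and its treatment in [JT].

## 2. Preliminaries

Throughout, $z$ and $\zeta$ are independent standard Gaussian vectors in $\mathbb R^n$. The symbol $\|\cdot\|$ denotes the Euclidean or operator norm, and $\|\cdot\|_F$ the Frobenius norm. We write $x(S)=\sum_{i\in S}x_i$. We often use Gaussian integration by parts, $\mathbb E[z_ig(z)]=\mathbb E[\partial_ig(z)]$.

Suppose $f(\emptyset)=0$. An ordering $\pi$ of $V$ with prefixes $S_0,\dots,S_n$ has the *greedy vector* $g^\pi$, given by $g^\pi_{\pi(j)}=f(S_j)-f(S_{j-1})$. The Lovász extension is $F(x)=\max_\pi\langle g^\pi,x\rangle$ for $x\in\mathbb R^n$. We use these standard facts [Edm, Lov]; see also [CGJS23, Section 2.1].

* The maximum is attained by every $\pi$ that sorts $x$ in nonincreasing order. Thus a subgradient costs one round of $n$ queries.
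* $F(1_S)=f(S)$. For $x\in[0,1]^n$, some prefix $S$ of the sorted order has $f(S)\le F(x)$.
* $\|g^\pi\|_1\le3\max|f|$.

Let $\mathcal U$ be a finite set of unit vectors. A convex function $F:\mathbb R^n\to\mathbb R$ *has normals in $\mathcal U$* if it is affine on each cell of a finite arrangement of hyperplanes, each orthogonal to a member of $\mathcal U$. The Lovász extension has normals $(e_i-e_j)/\sqrt2$.

Put $F_\eta(x)=\mathbb EF(x+\eta\zeta)$. This function is smooth, and each of its derivatives of positive order is bounded. That justifies all differentiation under expectations below.

**Lemma 5.** If $F$ is $L$-Lipschitz and has normals in $\mathcal U$, then
$$\nabla^2F_\eta(x)=\sum_{u\in\mathcal U}\omega_u(x)\,uu^\top,$$
where the $\omega_u$ are continuous and nonnegative, and $\sum_u\omega_u(x)\le L\sqrt n/\eta$.

*Proof.* Let $\Gamma$ be a facet between two cells, with normal $u_\Gamma\in\mathcal U$. Since $F$ is continuous, its gradient jumps by a multiple $c_\Gamma u_\Gamma$ when $\Gamma$ is crossed in direction $u_\Gamma$. Convexity gives $c_\Gamma\ge0$.

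Let $\varphi$ be the density of $N(x,\eta^2I)$. The divergence theorem on each cell gives
$$\nabla^2F_\eta(x)=-\int\nabla F\,(\nabla\varphi)^\top=\sum_\Gamma c_\Gamma\Big(\int_\Gamma\varphi\Big)u_\Gamma u_\Gamma^\top .$$
Group the facets by their normals. Finally,
$$\sum_u\omega_u(x)=\operatorname{tr}\nabla^2F_\eta(x)=\eta^{-1}\,\mathbb E\langle\nabla F(x+\eta\zeta),\zeta\rangle\le L\sqrt n/\eta.\qquad\blacksquare$$

**Lemma 6.** Let $\xi\sim N(0,1)$ and $\omega\in[0,W]$ be random variables, with any dependence between them. For every $\Lambda>0$,
$$\mathbb E[\omega\xi^2]\le\Lambda\,\mathbb E\omega+4We^{-\Lambda/2}.$$

*Proof.* We have $\omega\xi^2\le\Lambda\omega+W(\xi^2-\Lambda)_+$, and $\mathbb E(\xi^2-\Lambda)_+\le\int_\Lambda^\infty2e^{-s/2}\,ds=4e^{-\Lambda/2}$. ∎

## 3. A central path of Gaussians

**Theorem 7.** Let $F:\mathbb R^n\to\mathbb R$ be convex and 1-Lipschitz, with at most $k$ normals. Let $x^*$ minimize $F(x)+\frac12\|x\|^2$, and let $0<\delta\le1/2$. Given $k$ and a subgradient oracle for $F$, one can find $x$ with $\|x-x^*\|\le\delta$ in $O(\sqrt n\log(n/\delta))$ rounds and $\mathrm{poly}(n,k,1/\delta)$ queries.

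In this section, "polynomial" means bounded by a fixed power of $nk/\delta$. Set
$$\eta=\frac{\delta^2}{16\sqrt n},\qquad\beta=1+\frac{\sqrt n}{\eta},\qquad\Lambda=2\log\big(4(k+n)\beta\big),\qquad\psi=F_\eta+\tfrac12\|\cdot\|^2 .$$
Add $e_1,\dots,e_n$ to the set $\mathcal U$ of normals, so that $|\mathcal U|\le k+n$. Lemma 5 gives
$$\nabla^2\psi(x)=\sum_{u\in\mathcal U}\omega_u(x)uu^\top,\qquad0\le\omega_u\le\beta,\qquad I\preceq\nabla^2\psi\preceq\beta I.\tag{1}$$

### 3.1 The path

Write each nondegenerate Gaussian as $\mu=N(m,A^2)$, with $A$ symmetric and positive definite. For $t>0$, define
$$J_t(\mu)=t\,\mathbb E\psi(m+Az)-\log\det A.$$
Since $\mathbb E\|m+Az\|^2=\|m\|^2+\|A\|_F^2$, this is a smooth, $t$-strongly convex function of $(m,A)$. It tends to infinity at the boundary of its domain and at infinity. So it has a unique minimizer $\mu_t=N(m_t,A_t^2)$, which is smooth in $t$ by the implicit function theorem.

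The *chart at* $\mu=N(m,A^2)$ is the parametrization
$$(a,B)\mapsto N(m+Aa,\;AB^2A),\qquad a\in\mathbb R^n,\quad B=B^\top\succ0.$$
It is a diffeomorphism onto the set of all nondegenerate Gaussians, and $\mu$ has coordinates $(0,I)$. In this chart, $J_t$ equals the convex function
$$t\,\mathbb E\psi\big(m+A(a+Bz)\big)-\log\det B\tag{2}$$
plus a constant.

Put $h(z)=t\psi(m_t+A_tz)$. Stationarity of (2) in the chart at $\mu_t$, together with integration by parts, gives
$$\mathbb E\nabla h(z)=0,\qquad\mathbb E[\nabla h(z)z^\top]=\mathbb E\nabla^2h(z)=I.\tag{3}$$

**Lemma 8.** For all $t>0$:

(a) $\|m_t\|\le1$ and $(\beta t)^{-1}I\preceq A_t^2\preceq t^{-1}I$.

(b) $\|tA_t^2-I\|_F\le\sqrt{n\beta t}$.

(c) If $t\ge16n/\delta^2$, then $\|m_t-x^*\|\le\delta/2$.

*Proof.* Let $X=m_t+A_tz$ and $H=\mathbb E\nabla^2F_\eta(X)\succeq0$. By (3), $m_t=-\mathbb E\nabla F_\eta(X)$ and $(tA_t^2)^{-1}=I+H$. With (1), this gives (a).

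The matrix $HA_t=\mathbb E[\nabla F_\eta(X)z^\top]$ has operator norm at most 1. Hence $\|H\|\le\|A_t^{-1}\|\le\sqrt{\beta t}$. The eigenvalues of $I-(I+H)^{-1}$ lie in $[0,\|H\|]$, which gives (b).

By convexity and (3),
$$\psi(m_t)\le\mathbb E\psi(X)\le\psi(x^*)+\mathbb E\langle\nabla\psi(X),X-x^*\rangle=\psi(x^*)+n/t.$$
Also $0\le F_\eta-F\le\eta\sqrt n$. Strong convexity of $F+\frac12\|\cdot\|^2$ now gives $\frac12\|m_t-x^*\|^2\le\eta\sqrt n+n/t\le\delta^2/8$, proving (c). ∎

### 3.2 The path moves slowly

For $\mu=N(m,A^2)$ and $\mu'=N(m',A'^2)$, define
$$d_1(\mu,\mu')=\|A^{-1}(m'-m)\|,\qquad d_2(\mu,\mu')=\|A^{-1}A'^2A^{-1}-I\|_F .$$

**Lemma 9.** If $t'=te^{1/(20\sqrt n)}$, then $d_1(\mu_t,\mu_{t'})\le\sqrt\Lambda/8$ and $d_2(\mu_t,\mu_{t'})\le1/8$.

*Proof.* Let $(a(s),B(s))$ be the coordinates of $\mu_{te^s}$ in the chart at $\mu_t$. Let $(\dot a,\dot B)$ be their derivative at $s=0$.

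*Speed of the covariance.* Put $\mathcal E(a,B)=\mathbb Eh(a+Bz)$. Stationarity reads
$$e^s\,\nabla\mathcal E(a(s),B(s))=(0,B(s)^{-1}).$$
Differentiating at $s=0$ gives $(0,I)+\nabla^2\mathcal E\,(\dot a,\dot B)=(0,-\dot B)$. Take the inner product with $(\dot a,\dot B)$, and put
$$Q=\mathbb E\big[(\dot a+\dot Bz)^\top\nabla^2h(z)(\dot a+\dot Bz)\big]\ge0.$$
We get $Q+\|\dot B\|_F^2=-\operatorname{tr}\dot B\le\sqrt n\,\|\dot B\|_F$. Therefore
$$\|\dot B\|_F\le\sqrt n,\qquad Q\le n/4.\tag{4}$$

*Speed of the mean.* This is where the number of normals matters. By (1),
$$\nabla^2h(z)=\sum_u\omega_uv_uv_u^\top,\qquad\omega_u=\omega_u(m_t+A_tz),\quad v_u=\sqrt t\,A_tu.$$
The vectors $v_u$ do not depend on $z$. They satisfy $\|v_u\|\le1$ by Lemma 8(a), and $\sum_u(\mathbb E\omega_u)v_uv_u^\top=I$ by (3). Apply Lemma 6 to each Gaussian variable $\langle\dot Bv_u,z\rangle$:
$$\begin{aligned}
\mathbb E\big[(\dot Bz)^\top\nabla^2h(z)\,\dot Bz\big]
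&=\sum_u\mathbb E\big[\omega_u\langle\dot Bv_u,z\rangle^2\big]\\
&\le\sum_u\|\dot Bv_u\|^2\Big(\Lambda\,\mathbb E\omega_u+\frac1{k+n}\Big)\le(\Lambda+1)\|\dot B\|_F^2 .
\end{aligned}$$
Write $\dot a=(\dot a+\dot Bz)-\dot Bz$. By (3) and (4),
$$\|\dot a\|^2=\mathbb E[\dot a^\top\nabla^2h(z)\,\dot a]\le2Q+2(\Lambda+1)n\le4\Lambda n.\tag{5}$$

*Integration.* Write $m$, $A$ and $\Sigma=A^2$ for the parameters along the path, with dots for derivatives in the logarithm of the path parameter. Since $t$ was arbitrary, (4) and (5) show that everywhere on the path
$$\|A^{-1}\dot m\|\le2\sqrt{\Lambda n},\qquad\|A^{-1}\dot\Sigma A^{-1}\|_F\le2\sqrt n .$$
In particular $\dot\Sigma\preceq2\sqrt n\,\Sigma$. So between $t$ and $t'$ we have $\Sigma\preceq e^{1/10}A_t^2$, that is, $\|A_t^{-1}A\|^2\le e^{1/10}$. On this interval,
$$\|A_t^{-1}\dot m\|\le2e^{1/20}\sqrt{\Lambda n},\qquad\|A_t^{-1}\dot\Sigma A_t^{-1}\|_F\le2e^{1/10}\sqrt n .$$
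Integrate over a length of $1/(20\sqrt n)$, and use $e^{1/10}/10<1/8$. ∎

### 3.3 One step takes one round

Call $\mu'$ *visible from* $\mu$ if $d_1(\mu,\mu')\le\sqrt\Lambda$ and $d_2(\mu,\mu')\le1/4$.

**Lemma 10.** Suppose we are given $t$ and $\mu=N(m,A^2)$ such that $\mu_t$ is visible from $\mu$. Suppose also that $t$, $1/t$, $\|m\|$ and $\|A\|$ are polynomial. For any $\gamma\in(0,1)$, one round of $\mathrm{poly}(nk/\delta,1/\gamma)$ queries finds a Gaussian $N(\hat m,\hat A^2)$ such that, with probability at least $1-\gamma$,
$$\|\hat m-m_t\|^2+\|\hat A-A_t\|_F^2\le\gamma^2 .$$

*Proof.* Work in the chart at $\mu$. For $B\succ0$ we have $\|B-I\|_F\le\|B^2-I\|_F$. So the coordinates of $\mu_t$ lie in the convex set
$$\mathcal K=\{(a,B):\|a\|\le\sqrt\Lambda,\ B=B^\top,\ \|B-I\|_F\le1/4\}.$$
We minimize (2) over $\mathcal K$ by stochastic gradient descent. The quadratic and log-determinant terms are explicit, and their gradients on $\mathcal K$ have polynomial norm. It remains to estimate the gradient of $\mathbb EF_\eta(m+A(a+Bz))$.

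Draw independent standard Gaussian vectors $v$ and $\zeta$. With one query, compute
$$q=A\,\nabla F(m+Av+\eta\zeta).$$
Let $\rho$ be the density of $N(a,B^2)$ divided by the density of $N(0,I)$. By change of measure,
$$\rho(v)\,\Big(q,\ \operatorname{sym}\big(q\,(B^{-1}(v-a))^\top\big)\Big)\tag{6}$$
is an unbiased estimate of the required gradient at $(a,B)$. Here $\operatorname{sym}(C)=(C+C^\top)/2$. **The query point does not depend on $(a,B)$.**

To bound the second moment, use an eigenbasis of $B$, with eigenvalues $b_i\in[3/4,5/4]$. Completing the square gives
$$\mathbb E\rho(v)^2=\prod_i\frac{\exp\big(a_i^2/(2-b_i^2)\big)}{\sqrt{1-(1-b_i^2)^2}}\le2e^{3\Lambda}.$$
Here we used $2-b_i^2\ge7/16$ and $\sum_i(1-b_i^2)^2\le81/256$.

The same computation shows that the standard Gaussian measure, reweighted by $\rho^2/\mathbb E\rho^2$, is again Gaussian. Its mean $2(2I-B^2)^{-1}a$ has norm at most $5\sqrt\Lambda$, and its covariance is $B^2(2I-B^2)^{-1}\preceq4I$. Since $\|q\|\le\|A\|$, the second moment of (6) is
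$$O\big(\|A\|^2e^{3\Lambda}(n+\Lambda)\big).$$
This is polynomial, because $e^{3\Lambda}=(4(k+n)\beta)^6$.

We use the following standard guarantee [NJLS]. Consider a convex function on a compact convex set of diameter $D$, with unbiased gradient estimates of second moment at most $G^2$. Then $K$ steps of projected stochastic gradient descent, with averaging, give expected error $O(DG/\sqrt K)$.

Draw $K$ pairs $(v,\zeta)$ in advance and make all $K$ queries in one round. Then run the descent, using a fresh pair at each step. Take $K=\mathrm{poly}(nk/\delta,1/\gamma)$ large enough that the expected error in $J_t$ is at most $t\gamma^3/2$. By Markov's inequality, the error is at most $t\gamma^2/2$ with probability at least $1-\gamma$. The conclusion follows from the $t$-strong convexity of $J_t$ in the original coordinates $(m,A)$. ∎

### 3.4 Proof of Theorem 7

Let $t_0=1/(16n\beta)$ and $t_j=t_0e^{j/(20\sqrt n)}$. Let $T$ be the first index with $t_T\ge16n/\delta^2$. Then $T=O(\sqrt n\log(n/\delta))$.

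Start from $N(0,I/t_0)$. For $j=0,\dots,T$, apply Lemma 10 with parameter $t_j$ and the current Gaussian, and replace that Gaussian by the output. Return the final mean.

By Lemma 8(a) and (b), $\mu_{t_0}$ is visible from $N(0,I/t_0)$. Suppose step $j$ succeeds, with output $\hat\mu=N(\hat m,\hat A^2)$. By Lemma 8(a), $\|m_t\|$, $\|A_t\|$ and $\|A_t^{-1}\|$ are polynomial on $[t_0,t_T]$. For $\gamma\le1/(2\|A_{t_j}^{-1}\|)$ we have
$$\|\hat A^{-1}-A_{t_j}^{-1}\|_F\le2\|A_{t_j}^{-1}\|^2\gamma .$$
So replacing $\mu_{t_j}$ by $\hat\mu$ changes each of $d_1(\cdot,\mu_{t_{j+1}})$ and $d_2(\cdot,\mu_{t_{j+1}})$ by at most $\gamma$ times a fixed polynomial.

Choose an inverse-polynomial $\gamma\le\min\{\delta/2,\,1/(3T+3)\}$ small enough that these changes are at most $1/8$ for all $j$. By Lemma 9, $\mu_{t_{j+1}}$ is then visible from $\hat\mu$, and the hypotheses of Lemma 10 hold at the next step.

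All steps succeed with probability at least $2/3$. In that case, Lemma 8(c) shows that the final mean is within $\delta$ of $x^*$. ∎

## 4. Submodular minimization in $O(\sqrt n\log(n/\varepsilon))$ rounds

We first allow a number of queries polynomial in $1/\varepsilon$. The rounding is a robust form of Fujishige's minimum-norm-point theorem [Fuj].

**Lemma 11.** If $|f|\le1$, a set of value at most $f^*+\varepsilon$ can be found in $O(\sqrt n\log(n/\varepsilon))$ rounds with $\mathrm{poly}(n,1/\varepsilon)$ queries.

*Proof.* After changing $\varepsilon$ by a constant factor, we may assume $f(\emptyset)=0$ and $|f|\le1/3$. The Lovász extension $F$ is then 1-Lipschitz. Apply Theorem 7 with $\delta=\varepsilon/(3n^2)$ to obtain $x$.

For any $S$ and $s>0$, we have $F(x^*+s1_S)\le F(x^*)+sf(S)$. Optimality of $x^*$ therefore gives $f(S)\ge-x^*(S)$. In particular,
$$f^*\ge-\sum_{i:\,x_i^*>0}x_i^* .$$

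Now let $S_\tau=\{i:x_i^*>\tau\}$ with $\tau\ge0$. For small $s$ of either sign, an ordering that sorts $x^*$ also sorts $x^*+s1_{S_\tau}$. Hence $F(x^*+s1_{S_\tau})=F(x^*)+sf(S_\tau)$, and optimality gives
$$f(S_\tau)=-x^*(S_\tau)\le f^*+n\tau .$$

One of the $n+1$ values $\tau\in\{0,3\delta,\dots,3n\delta\}$ is more than $\delta$ away from every coordinate of $x^*$. For that value, $\{i:x_i>\tau\}=S_\tau$. Evaluate these $n+1$ level sets of $x$ in one round and return the best. Its error is at most $3n^2\delta=\varepsilon$. ∎

We now reduce the number of queries to polylogarithmic in $1/\varepsilon$, by repeatedly shrinking the range of $f$. Restricting to families defined by implications is a classical device [IFF, Sch]. The use of one cheap separating set for each pair is as in [DDS+].

**Proposition 12.** If $|f|\le1$, a set of value at most $f^*+\varepsilon$ can be found in $O(\sqrt n\log(n/\varepsilon))$ rounds with $\mathrm{poly}(n,\log(1/\varepsilon))$ queries.

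*Proof.* By a *lattice* we mean a family of subsets of $V$ given by explicit constraints of the forms "$i\in S$", "$j\notin S$" and "$i\in S\Rightarrow j\in S$". Such a family is closed under union and intersection. The lattice operations below reduce to graph reachability and need no queries.

*Step 1: minimizing over a lattice.* Let $\mathcal D$ be a nonempty lattice on which $\max f-\min f\le D$. Let $Z$ be its largest member. For $X\subseteq Z$, let $\overline X$ be the smallest member containing $X$, and define
$$g(X)=f(\overline X)+D|\overline X|-D|X| .$$
The function $S\mapsto f(S)+D|S|$ is monotone and submodular on $\mathcal D$. Moreover $\overline{X\cup Y}=\overline X\cup\overline Y$ and $\overline{X\cap Y}\subseteq\overline X\cap\overline Y$. Hence $g$ is submodular. Extend it to $2^V$ by ignoring elements outside $Z$.

We have $\min g=\min_{\mathcal D}f$ and $f(\overline X)\le g(X)$. Also $\max g-\min g\le(n+1)D$, and a query to $g$ costs one query to $f$. So Lemma 11, applied to a shifted and rescaled $g$, minimizes $f$ over $\mathcal D$ to within
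$$\alpha=\frac{D}{2n(n+1)^2}$$
in $O(\sqrt n\log n)$ rounds and $\mathrm{poly}(n)$ queries.

*Step 2: shrinking the range.* We maintain a lattice $\mathcal L$ and a number $D$ with the following invariant: $\mathcal L$ contains every minimizer, and $f\le f^*+D$ on $\mathcal L$. Initially $\mathcal L=2^V$ and $D=2$.

Introduce two symbols $\top$ and $\bot$. For $i\in V\cup\{\top\}$ and $j\in V\cup\{\bot\}$, say that $S\subseteq V$ *separates* $(i,j)$ if $i\in S\cup\{\top\}$ and $j\notin S$. The members of $\mathcal L$ that separate $(i,j)$ form a lattice $\mathcal L_{ij}$. Note that $\mathcal L_{\top\bot}=\mathcal L$.

In one phase, apply Step 1 to all nonempty $\mathcal L_{ij}$ in parallel, obtaining sets $S_{ij}\in\mathcal L_{ij}$. Call $(i,j)$ *forbidden* if
$$f(S_{ij})>f(S_{\top\bot})+\alpha .$$
Let $\mathcal L'$ be the lattice of members of $\mathcal L$ that separate no forbidden pair.

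If a minimizer separates $(i,j)$, then $f(S_{ij})\le f^*+\alpha$, so $(i,j)$ is not forbidden. Thus $\mathcal L'$ contains every minimizer.

Now let $S\in\mathcal L'$. Every pair that $S$ separates has $f(S_{ij})\le f^*+2\alpha$, and
$$S=\bigcup_{i\in S\cup\{\top\}}\ \bigcap_{j\in(V\setminus S)\cup\{\bot\}}S_{ij}.$$
The function $f-f^*$ is nonnegative and submodular, so it is subadditive under both union and intersection. Therefore $f(S)-f^*\le2(n+1)^2\alpha=D/n$. The invariant holds for $\mathcal L'$ and $D/n$.

After $R=\lceil\log(2/\varepsilon)/\log n\rceil$ phases, output any member of the lattice. The number of rounds is $O(R\sqrt n\log n)=O(\sqrt n\log(n/\varepsilon))$. Repeat each call $O(\log(nR))$ times in parallel, so that all calls succeed with probability at least $2/3$. ∎

## 5. Submodular minimization in $O(\varepsilon^{-1}\log(n/\varepsilon))$ rounds

**Proposition 13.** If $|f|\le1$, a set of value at most $f^*+\varepsilon$ can be found in $O(\varepsilon^{-1}\log(n/\varepsilon))$ rounds with $\widetilde O(n^2/\varepsilon^3)$ queries.

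Replacing $f$ by $(f-f(\emptyset))/2$, we may assume $f(\emptyset)=0$. Let $F$ be the Lovász extension. In this section, products, squares, absolute values and inequalities of vectors are coordinatewise. A scalar added to a vector is added to every coordinate.

Fix a number $T$ of iterations, and set
$$\Lambda=2\log(216nT),\qquad s=160\Lambda,\qquad P(b,\theta)=\mathbb EF_1\big(b+\theta z/\sqrt\Lambda\big)\quad(b,\theta\in\mathbb R^n).$$
Here $F_1$ is $F_\eta$ with $\eta=1$. The function $P$ is jointly convex, and $P(b,\theta)\ge F(b)$ by Jensen's inequality. The gradient $\nabla_bP$ is an average of greedy vectors. Integration by parts gives
$$\partial_{\theta_i}P=\theta_iH_i/\Lambda,\qquad H_i=\mathbb E\,\partial_{ii}F_1\big(b+\theta z/\sqrt\Lambda\big)\ge0.\tag{7}$$

By Lemma 5, $\nabla^2F_1$ is a nonnegative combination of the matrices $(e_i-e_j)(e_i-e_j)^\top$. Also $\partial_{ii}F_1(x)=\mathbb E[\zeta_i\,\partial_iF(x+\zeta)]$. Hence, for every vector $d$,
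$$d^\top\nabla^2F_1\,d\le2\sum_i(\partial_{ii}F_1)\,d_i^2,\qquad0\le\partial_{ii}F_1\le3.\tag{8}$$

### 5.1 A separable upper bound

The next lemma bounds the second-order error of a step using only the gradient at its starting point. It does not require the Hessian to be stable along the step.

**Lemma 14.** Let $\theta\ge s-1$, $|d|\le1$ and $|v|\le2$. Put $q=(d^2+v^2)/26$. Then
$$P(b+d,\theta+v)\le P(b,\theta)+\langle\nabla P(b,\theta),(d,v+q)\rangle+1/T .$$

*Proof.* We join the two points by a parabola. For $r\in[0,1]$, let
$$\theta(r)=\theta+rv+r(1-r)q,\qquad p(r)=P(b+rd,\theta(r)).$$
Then $p(1)=P(b+d,\theta+v)$ and $p'(0)=\langle\nabla P(b,\theta),(d,v+q)\rangle$. It suffices to prove $p''\le2/T$.

We have $\theta(r)\ge s-3\ge156\Lambda$ and $\theta''=-2q$. Since $q\le1/5$ and $|\theta'|\le|v|+q$, we also have
$$|\theta'|\le3,\qquad d^2+\theta'^2\le d^2+2v^2+2q^2\le3(d^2+v^2).$$
Evaluate $H_i$ and the derivatives of $F_1$ along the curve. By (7), (8) and then Lemma 6,
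$$\begin{aligned}
p''(r)&\le2\sum_i\mathbb E\Big[\partial_{ii}F_1\cdot\big(d_i+\theta_i'z_i/\sqrt\Lambda\big)^2\Big]-2\sum_iq_i\,\theta_i(r)H_i/\Lambda\\
&\le4\sum_iH_i(d_i^2+\theta_i'^2)+48e^{-\Lambda/2}\|\theta'\|^2-12\sum_iH_i(d_i^2+v_i^2)\\
&\le432\,ne^{-\Lambda/2}=2/T.\qquad\blacksquare
\end{aligned}$$

### 5.2 The algorithm

Start with $a_0=b_0=x_0=0$. For $t=1,\dots,T$:

1. Let $p_t=(b_{t-1}+x_{t-1},\ s-x_{t-1}^2)$. In one round, compute an estimate $(y_t,w_t)$ of $\nabla P(p_t)$ with $w_t\ge0$.
2. Set $a_t=a_{t-1}+y_t$.
3. Choose $x_t\in[0,1]^n$ minimizing $\langle a_t,x\rangle+\langle w_t,x^2\rangle$.
4. Set $b_t=b_{t-1}+x_t$.

Finally, sort $b_T/T\in[0,1]^n$ and output the best prefix.

For step 1, write $p_t=(b,\theta)$, and let $g$ be the greedy vector at $b+\theta z/\sqrt\Lambda+\zeta$. Then $(g,\,gz/\sqrt\Lambda)$ is an unbiased estimate of $\nabla P(p_t)$. Its second moment is at most 27, because $\|g\|\le3$ and $\mathbb E\|z\|_\infty^2\le\Lambda+4ne^{-\Lambda/2}\le2\Lambda$.

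Average $54nT^2$ independent samples, and replace negative entries of the second component by zero. By (7), this replacement does not increase the error. By Cauchy–Schwarz in $\mathbb R^{2n}$, the error
$$\nu_t=\|(y_t,w_t)-\nabla P(p_t)\|_1$$
satisfies $\mathbb E\nu_t\le1/T$. The algorithm uses $T+1$ rounds and $O(n^2T^3)$ queries.

### 5.3 Analysis

Define
$$\Theta_t(u)=s-u^2+\tfrac12(u-x_t)^2,\qquad\Phi_t=\max_{u\in[0,1]^n}\big[P(b_t,\Theta_t(u))-\langle a_t,u\rangle\big].$$

**Lemma 15.** $\Phi_t\le\Phi_{t-1}+1/T+5\nu_t$.

*Proof.* Let $\ell(p)=P(p_t)+\langle(y_t,w_t),\,p-p_t\rangle$. Fix $u\in[0,1]^n$, and put $d=x_t-x_{t-1}$ and $e=u-x_t$. Then
$$(b_t,\Theta_t(u))=p_t+(d,v),\qquad v=x_{t-1}^2-u^2+\tfrac12e^2 .$$
We have $|d|\le1$ and $|v|\le2$. Also $|v|\le2|d+e|+\frac12|e|\le2|d|+\frac52|e|$, so
$$q=(d^2+v^2)/26\le\tfrac12(d^2+e^2).$$
Apply Lemma 14 at $p_t$. Replacing the gradient by its estimate costs at most $3\nu_t$. Since $w_t\ge0$, we obtain
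$$P(b_t,\Theta_t(u))\le\ell\big(b_t,\ s-u^2+e^2+\tfrac12d^2\big)+1/T+3\nu_t.\tag{9}$$

Optimality of $x_t$ gives $\langle a_t+2w_tx_t,\,e\rangle\ge0$. Since $u^2-e^2=x_t^2+2x_te$, this says
$$\langle a_t,u\rangle+\langle w_t,u^2-e^2\rangle\ge\langle a_t,x_t\rangle+\langle w_t,x_t^2\rangle.\tag{10}$$

Note that $s-x_t^2+\frac12d^2=\Theta_{t-1}(x_t)$. Combining (9) and (10),
$$\begin{aligned}
P(b_t,\Theta_t(u))-\langle a_t,u\rangle
&\le\ell(b_t,\Theta_{t-1}(x_t))-\langle a_t,x_t\rangle+1/T+3\nu_t\\
&=\ell(b_{t-1},\Theta_{t-1}(x_t))-\langle a_{t-1},x_t\rangle+1/T+3\nu_t\\
&\le P(b_{t-1},\Theta_{t-1}(x_t))-\langle a_{t-1},x_t\rangle+1/T+5\nu_t .
\end{aligned}$$
In the equality, two terms $\langle y_t,x_t\rangle$ cancel. The last line uses convexity of $P$ and the fact that $(b_{t-1},\Theta_{t-1}(x_t))$ is within $\ell_\infty$-distance 2 of $p_t$. That line is at most $\Phi_{t-1}+1/T+5\nu_t$. Maximize over $u$. ∎

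*Proof of Proposition 13.* We have $F(x)\le3\|x\|_\infty$, $\ 0\le\Theta_0(u)\le s$, and $\mathbb E\|z\|_\infty\le\sqrt{2\log(2n)}\le\sqrt\Lambda$. Hence
$$\Phi_0\le3\big(1+160\sqrt\Lambda\big)\sqrt\Lambda\le483\Lambda .$$
Let $S^*$ be a minimizer. Every greedy vector has $g(S^*)\le f^*$, so $a_T(S^*)\le Tf^*+\sum_t\nu_t$. Taking $u=1_{S^*}$ gives
$$\Phi_T\ge F(b_T)-Tf^*-\sum_t\nu_t .$$
Sum Lemma 15 over $t$, take expectations, and use the positive homogeneity of $F$. The output $S$ satisfies
$$\mathbb Ef(S)-f^*\le\mathbb EF(b_T/T)-f^*\le\frac{483\Lambda+7}{T}.$$
This is at most $\varepsilon/3$ for a suitable $T=O(\varepsilon^{-1}\log(n/\varepsilon))$. Markov's inequality finishes the proof. ∎

**Proof of Theorem 2.** If $1/\varepsilon\le\sqrt n$, use Proposition 13, which then makes $\mathrm{poly}(n)$ queries. Otherwise use Proposition 12. ∎

## 6. Removing the dependence on $n$

For small $M$ we use a search tree. Its depth bound adapts the "anchor" argument of [CGJS23, Section 3].

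**Lemma 16.** An integer-valued submodular function with $|f|\le M$ can be minimized deterministically in $4M+2$ rounds with $O(16^Mn)$ queries.

*Proof.* Each node is a pair $L\subseteq U$, and the root is $(\emptyset,V)$. At a node, one round of $O(n)$ queries determines
$$X=\{i\in U\setminus L:f(L+i)\le f(L)\},\qquad Y=\{i\in U\setminus(L\cup X):f(U-i)\le f(U)\}.$$
Put $L'=L\cup X$ and $U'=U\setminus Y$. If $L'=U'$, the node is a leaf with candidate $L'$. Otherwise choose $i\in U'\setminus L'$ and create the children $(L'+i,U')$ and $(L',U'-i)$. Process each level of the tree in parallel. Then evaluate all candidates and return the best.

Consider any set between $L$ and $U$. By submodularity, adding an element of $X$ or deleting an element of $Y$ cannot increase its value. So if a minimizer lies between $L$ and $U$, one also lies between $L'$ and $U'$. Hence some candidate is a minimizer.

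By integrality, the branching element $i$ at $(L,U)$ satisfies
$$f(L+i)\ge f(L)+1,\qquad f(U-i)\ge f(U)+1 .$$
Along a path from the root, let $I$ be the set of branching elements that were included, and $E$ the set of those excluded. At each node, the earlier elements of $I$ lie in $L$, and the earlier elements of $E$ lie outside $U$. Submodularity and telescoping give
$$f(I)-f(\emptyset)\ge|I|,\qquad f(V\setminus E)-f(V)\ge|E| .$$
Thus every path has at most $4M$ branchings, and the bounds follow. ∎

**Proof of Theorem 3.** If $M\le\log_2n$, use Lemma 16. If $\log_2n<M\le2^n$, Theorem 1 uses $O(M\log(nM))=O(M^2)$ rounds and $\mathrm{poly}(n)$ queries. If $M>2^n$, use a strongly polynomial algorithm [IFF, Sch]. It makes $\mathrm{poly}(n)=O(M^2)$ queries, and so takes at most that many rounds. ∎

## 7. Matroid intersection

**Proof of Theorem 4.** Let $\mathcal I_1$ and $\mathcal I_2$ be the two families of independent sets. We first compute
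$$\mathrm{OPT}(w)=\max\{w(I):I\in\mathcal I_1\cap\mathcal I_2\}$$
for any $w\in\{0,\dots,W\}^n$ with $1\le W\le\mathrm{poly}(n)$.

Put $h_j(x)=\max_{I\in\mathcal I_j}x(I)$ and $G(x)=h_1(x)+h_2(w-x)$. The weight-splitting theorem [Edm, Fra] states that $\min_xG(x)=\mathrm{OPT}(w)$. Each $h_j$ is monotone and depends only on the positive part of its argument. So clipping $x$ to the box $0\le x\le w$ does not increase $G$, and $G$ has a minimizer of norm at most $W\sqrt n$.

The matroid greedy algorithm depends only on the order and signs of the weights. Hence $G$ has normals among the vectors $e_i$ and $(e_i-e_j)/\sqrt2$. One round of rank queries on prefixes gives the value of $G$ and a subgradient of the form $1_{I_1}-1_{I_2}$. In particular, $G$ is $\sqrt n$-Lipschitz.

Apply Theorem 7 with
$$F(x)=\frac{G(Rx)}{R\sqrt n},\qquad R=2n^{3/2}W^2,\qquad\delta=\frac1{4R\sqrt n}.$$
Comparing $x^*$ with the rescaled minimizer of $G$ gives $G(Rx^*)\le\mathrm{OPT}(w)+1/4$. So a successful run returns $x$ with
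$$\mathrm{OPT}(w)\le G(Rx)\le\mathrm{OPT}(w)+1/2 .$$
Run $O(\log n)$ copies in parallel and round down the smallest value. This gives $\mathrm{OPT}(w)$ in $O(\sqrt n\log n)$ rounds, with failure probability at most $1/(10(n+1))$.

Now let $w_i=10n^2+\rho_i$, where the $\rho_i$ are independent and uniform in $\{1,\dots,10n\}$. Every maximum-weight common independent set then has maximum cardinality. The isolation lemma [MVV] says that, under independent uniform weights from $K$ consecutive integers, a nonempty family of subsets of $[n]$ has a unique maximum-weight member with probability at least $1-n/K$. So with probability at least $9/10$ the optimum $I^*$ is unique.

In that case, $i\in I^*$ if and only if $\mathrm{OPT}(w+e_i)>\mathrm{OPT}(w)$. Compute all $n+1$ values in parallel. ∎
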